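\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{conj}[mainthm]{Conjecture}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hN}{\widehat{N}}

\begin{document}

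\title[Brauer characters and coprime actions]{Brauer characters and coprime actions:\\ a reduction to cyclic operator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ act coprimely on a finite group $G$ and let $\ell$ be any prime. We prove that the number of $A$-invariant irreducible $\ell$-Brauer characters of $G$ equals the number of irreducible $\ell$-Brauer characters of $\C_G(A)$. Feng and Sp\"ath deduced this conjecture of Navarro from a unitriangularity hypothesis on groups of Lie type, and Feng and Wu proved it for $\ell>3$. Our proof needs no such hypothesis and no representation theory of simple groups: in the critical case we replace $A$ by a cyclic group and compute a trace. We also give a direct proof of the going-up theorem of Feng and Sp\"ath for unitriangular basic sets.
\end{abstract}

\maketitle

\section{Introduction}

Much less is known about the set $\IBr(G)$ of irreducible $\ell$-Brauer characters of a finite group $G$ than about its set $\Irr(G)$ of ordinary irreducible characters. Coprime actions illustrate the gap. If a finite group $A$ of order prime to $|G|$ acts on $G$ by automorphisms, then the Glauberman--Isaacs correspondence matches the $A$-invariant members of $\Irr(G)$ with $\Irr(\C_G(A))$, see \cite[\S13]{Is76}. Its numerical counterpart for the set $\IBr_A(G)$ of $A$-invariant irreducible Brauer characters was proposed in \cite{Na94}.

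\begin{conj}[Navarro 1994]\label{conj}
If $A$ acts coprimely on $G$, then $|\IBr_A(G)|=|\IBr(\C_G(A))|$.
\end{conj}

Uno \cite{Un83} proved this equality for $\ell$-solvable groups. For cyclic $A$ it follows from Brauer's permutation lemma, and this also settles the case of quasi-simple $G$, see \cite{NST17}. Sp\"ath and Vallejo \cite{SV16} showed that the general case would follow from a much stronger property of the simple groups, the \emph{inductive Brauer--Glauberman condition}. Navarro, Sp\"ath and Tiep \cite{NST17} checked that condition for several families, and Farrell and Ruhstorfer \cite{FR21} established the part of it that concerns fake Galois actions.

Building on these works, Feng and Sp\"ath \cite[Thm.~3]{FS23} proved Conjecture~\ref{conj} under a hypothesis on the groups of Lie type with non-cyclic outer automorphism group. They require that these groups and their regular embeddings have unitriangular decomposition matrices in non-defining characteristic, compatibly with linear characters and field automorphisms \cite[Hyp.~5.5]{FS23}. Recently Feng and Wu \cite{FW26} obtained the conjecture for $\ell>3$ without unitriangularity. Both proofs go through the inductive condition, Lusztig series, and the $A(\infty)$ theorem of Cabanes and Sp\"ath on characters of groups of Lie type.

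We prove the conclusion of \cite[Thm.~3]{FS23} with no hypothesis, and with none of these tools.

\begin{mainthm}\label{main}
Conjecture~\ref{conj} holds for all finite groups and all primes $\ell$.
\end{mainthm}

\begin{maincor}\label{maincor}
If $A$ acts coprimely on $G$, then $\IBr(G)$ and the set of $\ell$-regular conjugacy classes of $G$ are isomorphic $A$-sets.
\end{maincor}

To our knowledge these statements were open for $\ell=2$ and $\ell=3$.

The proof begins as the reduction in \cite{SV16} does. One passes to a projective version of the conjecture, stated here for twisted group algebras, and uses Clifford theory to reach the case $G=\C_G(A)N$, where $N$ is a minimal $A$-stable normal subgroup. The difficult case is that of non-abelian $N$. The inductive condition serves to compare the Clifford theory above the characters of $N$ with that above the characters of $\C_N(A)$. We avoid this comparison. Instead we construct a single automorphism $\sigma$, usually not induced by an element of $A$, that fixes the same elements of $G$ and the same irreducible Brauer characters as $A$. It is a twisted cyclic shift of direct factors of $N$. Brauer's trace argument, applied to $\sigma$, then finishes the proof. Such shifts are familiar from Frobenius maps on products of algebraic groups; the new step is to substitute one for $A$.

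Besides textbook material, we use the odd order theorem and the fact that a coprime automorphism group of a simple group is cyclic. Both are also used in the earlier approaches. We do not verify the inductive Brauer--Glauberman condition, and we do not construct a canonical bijection.

In \S\ref{prelim} we set up twisted group algebras and their Clifford theory. In \S\ref{cyclic} we treat cyclic actions and construct $\sigma$. Theorem~\ref{main} and Corollary~\ref{maincor} are proved in \S\ref{proof}. The independent \S\ref{unitri} contains a short proof of the other general result of \cite{FS23}, the going-up theorem for unitriangular basic sets.

\section{Preliminaries}\label{prelim}

\subsection{Some notation}
We fix a prime $\ell$, the field $k=\overline{\mathbb F}_\ell$, and the embedding $\iota\colon k^\times\to\mathbb C^\times$ used to define Brauer characters. Throughout, $G$ and $A$ are finite groups, and actions are on the right.

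A \emph{twisted group algebra} of $G$ is a $k$-algebra $R=\bigoplus_{g\in G}R_g$ with $\dim R_g=1$ and $R_gR_h=R_{gh}$ for all $g,h\in G$. Its non-zero homogeneous elements form a group $\hG$, a central extension of $G$ by $k^\times$. For $H\le G$ we put $R_H=\bigoplus_{h\in H}R_h$ and let $\widehat H$ be the preimage of $H$ in $\hG$.

Let $\hG_{\ell'}$ be the preimage of the set of $\ell$-regular elements of $G$. Its elements have finite order prime to $\ell$, so every finite-dimensional $R$-module has a Brauer character $\hG_{\ell'}\to\mathbb C$. We write $\IBr(R)$ for the set of Brauer characters of the simple $R$-modules. Thus $\IBr(kG)$ is identified with $\IBr(G)$.

As $k^\times$ is a torsion group, $\hG$ has a finite subgroup $X$ that maps onto $G$. The $R$-modules are the $kX$-modules on which each $z\in X\cap k^\times$ acts as the scalar $z$. So the following two facts are the usual ones \cite[Chapters~2 and~8]{Na98}, applied to $X$.
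\begin{itemize}
\item $\IBr(R)$ is a basis of the space $\cf(R)$ of functions $f\colon\hG_{\ell'}\to\mathbb C$ that are invariant under $\hG$-conjugation and satisfy $f(zx)=\iota(z)f(x)$ for $z\in k^\times$.
\item Let $N\unlhd G$. A simple $R$-module is semisimple over $R_N$, and its constituents form a $G$-orbit in $\IBr(R_N)$. For $\theta\in\IBr(R_N)$ with stabilizer $T$ in $G$, induction is a bijection $\IBr(R_T\mid\theta)\to\IBr(R\mid\theta)$, the \emph{Clifford correspondence}. Here $\IBr(R\mid\theta)$ denotes the set of members of $\IBr(R)$ lying over $\theta$.
\end{itemize}

\subsection{Coprime actions}
We quote two results. The first is standard; see \cite[Lemma~3.24, Cor.~3.28, Lemma~4.28]{Is08} and \cite[Cor.~13.10]{Is76}. The solvability assumption made there holds by the odd order theorem.

\begin{lem}\label{coprime}
Let $A$ act coprimely on $G$, and put $C=\C_G(A)$.
\begin{enumerate}[\rm(i)]
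\item {\rm(Glauberman)} If $G\rtimes A$ acts on a non-empty set and $G$ is transitive, then the fixed points of $A$ form exactly one $C$-orbit.
\item $G=C[G,A]$, and $\C_{G/N}(A)=CN/N$ for every $A$-stable $N\unlhd G$.
\item The map $K\mapsto K\cap C$ is a bijection from the $A$-stable conjugacy classes of $G$ to the conjugacy classes of $C$.
\end{enumerate}
\end{lem}

The second is a well-known consequence of the classification of finite simple groups; see \cite[Thm.~2.5.12]{GLS98} and \cite[\S2]{MNS15}.

\begin{thm}\label{cfsg}
If $S$ is a non-abelian finite simple group, then every subgroup of $\Aut(S)$ of order prime to $|S|$ is cyclic.
\end{thm}

We say that $A$ \emph{acts coprimely on $R$} if $\gcd(|A|,|G|)=1$ and $A$ acts on $R$ by $k$-algebra automorphisms that permute the subspaces $R_g$. Then $A$ acts on $\hG$, on $G$ and on $\IBr(R)$. A subscript $A$, as in $\IBr_A(R)$, indicates the $A$-invariant characters.

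\emph{Until the end of \S\ref{cyclic}, $A$ acts coprimely on a twisted group algebra $R$ of $G$, and $C=\C_G(A)$.}

\begin{lem}\label{trivial}
The group $A$ fixes every element of $R_C$.
\end{lem}

\begin{proof}
For $c\in C$, an element $a\in A$ acts on the line $R_c$ by a scalar $\mu(c,a)$. The map $\mu\colon C\times A\to k^\times$ is multiplicative in each variable. Hence $\mu^{|C|}=\mu^{|A|}=1$, and so $\mu=1$.
\end{proof}

\subsection{Clifford theory}
Let $N$ be an $A$-stable normal subgroup of $G$. The next lemma is Clifford's construction \cite{Cl37}, in a form that involves no choices and is therefore equivariant. A version for character triples is in \cite[\S5]{MNS15}.

\begin{lem}\label{clifford}
Let $\theta\in\IBr_A(R_N)$ have stabilizer $T$ in $G$. There is a twisted group algebra $R'$ of $T/N$, with a coprime action of $A$ inducing the natural action on $T/N$, such that for every $A$-stable subgroup $H$ with $N\le H\le G$ there is an $A$-equivariant bijection
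$$\IBr(R_H\mid\theta)\longrightarrow\IBr(R'_{(H\cap T)/N}).$$
\end{lem}

\begin{proof}
The Clifford correspondence is $A$-equivariant, so we may assume $T=G$. Let $V$ afford $\theta$, and let $I$ be its annihilator in $R_N$. Then $I$ is stable under $A$ and under conjugation by $\hG$. Hence $IR$ is an $A$-stable ideal, and $\overline R=R/IR$ is graded by $G/N$ with identity component $E=R_N/I\cong\End_k(V)$.

Each component of $\overline R$ has the form $Eu$ for a unit $u$ normalizing $E$. All $k$-algebra automorphisms of $E$ are inner, so we may choose $u$ to centralize $E$. The centralizer of $E$ in $Eu$ is then $ku$. Therefore the centralizer $R'$ of $E$ in $\overline R$ is an $A$-stable twisted group algebra of $G/N$, and
$$R_H/IR_H=E\otimes_kR'_{H/N}.$$
The simple $R_H$-modules over $\theta$ are those annihilated by $I$. So they are the modules $V\otimes W$ with $W$ a simple $R'_{H/N}$-module. We recover $W$ as the only simple constituent of the restriction to $R'_{H/N}$, and this description is $A$-equivariant.
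\end{proof}

\begin{lem}\label{over}
\begin{enumerate}[\rm(i)]
\item The set $\IBr_A(R)$ is the disjoint union of the sets $\IBr_A(R\mid\theta)$, where $\theta$ runs over representatives of the $C$-orbits on $\IBr_A(R_N)$.
\item If $G=CN$, then a member of $\IBr(R)$ is $A$-invariant if and only if it lies over a member of $\IBr_A(R_N)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma~\ref{coprime}(i) to the $G$-orbit in $\IBr(R_N)$ lying under a given member of $\IBr_A(R)$. This also gives the ``only if'' part of (ii). Conversely, let $G=CN$ and $\theta\in\IBr_A(R_N)$. In the notation of Lemma~\ref{clifford}, the group $A$ centralizes $T/N$, so it acts trivially on $R'$ by Lemma~\ref{trivial}. Hence it acts trivially on $\IBr(R\mid\theta)$.
\end{proof}

\section{Cyclic groups of operators}\label{cyclic}

\subsection{Brauer's permutation lemma}
For $g\in G$, conjugation by $\hG$ makes $\C_G(g)$ act on the line $R_g$ through a homomorphism $\gamma_g\colon\C_G(g)\to k^\times$. Call $g$ and its conjugacy class \emph{good} for $R$ if $g$ is $\ell$-regular and $\gamma_g=1$. Part (i) below is classical, and part (ii) adapts Brauer's argument to twisted group algebras.

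\begin{prop}\label{brauer}
\begin{enumerate}[\rm(i)]
\item The number of good classes of $G$ is $|\IBr(R)|$.
\item If the permutation group induced by $A$ on $\IBr(R)$ is cyclic, then $|\IBr_A(R)|=|\IBr(R_C)|$.
\end{enumerate}
\end{prop}

\begin{proof}
For an $\ell$-regular class $K$ of $G$, let $L_K$ be the space of functions in $\cf(R)$ supported on the preimage of $K$. Such a function is determined by its value at any one point above $K$, and this value can be non-zero precisely when $K$ is good. So $\cf(R)$ is the direct sum of the lines $L_K$ with $K$ good. This proves (i).

We claim that $c\in C$ is good for $R$ if and only if it is good for $R_C$. Indeed $\gamma_c$ is $A$-invariant, so it is trivial on $[\C_G(c),A]$, while $\C_G(c)=\C_C(c)[\C_G(c),A]$ by Lemma~\ref{coprime}(ii). It follows from Lemma~\ref{coprime}(iii), and from (i) for $R_C$, that $G$ has exactly $|\IBr(R_C)|$ good classes that are $A$-stable. For each such class $K$ the group $A$ acts trivially on $L_K$, because it fixes the points above $K\cap C$ by Lemma~\ref{trivial}.

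Now let $a\in A$ generate the group induced on the basis $\IBr(R)$. Every element of $A$ acts on $\cf(R)$ as a power of $a$. So $a$ and $A$ fix the same members of $\IBr(R)$ and stabilize the same lines $L_K$. The trace of $a$ on $\cf(R)$ is therefore $|\IBr_A(R)|$ when computed in the basis $\IBr(R)$, and $|\IBr(R_C)|$ when computed from the lines $L_K$.
\end{proof}

\subsection{Changing the group of operators}
The following is the key step.

\begin{prop}\label{shift}
Let $N$ be minimal among the non-trivial $A$-stable normal subgroups of $G$. Suppose that $N$ is non-abelian and $G=CN$. Then there is a cyclic group $\langle\sigma\rangle$ acting coprimely on $R$ such that
$$\C_G(\sigma)=C\qquad\text{and}\qquad\IBr_{\langle\sigma\rangle}(R)=\IBr_A(R).$$
\end{prop}

\begin{proof}
The group $N$ is a direct product of non-abelian simple groups, and $C\times A$ permutes these transitively because $G=CN$. Let $S$ be one of them, and let $M$ be the product of its $C$-conjugates. Put $B=\N_A(S)$ and let $a_1,\dots,a_r$ represent the right cosets of $B$ in $A$. By coprimality, the stabilizer of $S$ in $C\times A$ is $\N_C(S)\times B$. Hence
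$$N=M^{a_1}\times\dots\times M^{a_r},$$
and $C\times B$ normalizes $M$. Since $\C_B(S)$ commutes with $C$, it centralizes $M$, and so it acts trivially on $R_M$ by Lemma~\ref{trivial}. By Theorem~\ref{cfsg} there is thus an element $b\in B$ that generates the group induced by $B$ on $R_M$.

For $i\ne j$, taking commutators in $\hG$ gives a map $M^{a_i}\times M^{a_j}\to k^\times$ that is multiplicative in each variable. It is trivial because $M$ is perfect. We may therefore identify the algebras $R_M^{\otimes r}$ and $R_N$ through
$$x_1\otimes\dots\otimes x_r\longmapsto x_1^{a_1}\cdots x_r^{a_r}.$$
Define an automorphism $\sigma$ of $R_N$ by
$$(x_1\otimes\dots\otimes x_r)^\sigma=x_r^{\,b}\otimes x_1\otimes\dots\otimes x_{r-1}.$$
It permutes the homogeneous components, and $\sigma^r=b\otimes\dots\otimes b$. So its order divides $r|B|=|A|$. By Lemma~\ref{trivial}, conjugation by $\hC$ commutes with the action of $A$. Hence $\hC$ acts diagonally on $R_M^{\otimes r}$, and this action commutes with $\sigma$.

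We next compare fixed points. Let $\Omega$ be either $M$ or $\IBr(R_M)$. Our identification turns $N$, respectively $\IBr(R_N)$, into $\Omega^r$. If $a\in A$ and $a_ia=b'a_j$ with $b'\in B$, then $a$ applies $b'$ to the $i$-th entry of a tuple and moves it to position $j$. Every triple $(i,j,b')$ arises in this way, namely from $a=a_i^{-1}b'a_j$. So the tuples fixed by $A$ are the constant tuples $(\omega,\dots,\omega)$ with $\omega$ fixed by $B$. The tuples fixed by $\sigma$ are the constant ones with $\omega$ fixed by $b$. By the choice of $b$ these are the same, so
\begin{equation}\label{fixed}\tag{$*$}
\C_N(\sigma)=C\cap N\qquad\text{and}\qquad\IBr_{\langle\sigma\rangle}(R_N)=\IBr_A(R_N).
\end{equation}

By \eqref{fixed} and Lemma~\ref{trivial}, applied to $\langle\sigma\rangle$ and $R_N$, the map $\sigma$ fixes $\hC\cap\hN$ pointwise. Hence
$$(cx)^\sigma=c\,x^\sigma\qquad(c\in\hC,\ x\in\hN)$$
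is a well-defined extension of $\sigma$ to $\hG=\hC\hN$, of the same order. It is an automorphism because $\sigma$ commutes with conjugation by $\hC$. It fixes $k^\times$ pointwise, so it extends linearly to an automorphism of $R$.

Thus $\langle\sigma\rangle$ acts coprimely on $R$, and $\C_G(\sigma)=C\,\C_N(\sigma)=C$. Lemma~\ref{over}(ii) now applies both to $A$ and to $\langle\sigma\rangle$. Together with \eqref{fixed} it gives $\IBr_{\langle\sigma\rangle}(R)=\IBr_A(R)$.
\end{proof}

\section{Proof of Navarro's conjecture}\label{proof}

Theorem~\ref{main} is the case $R=kG$ of the following statement.

\begin{thm}\label{twisted}
Let $A$ act coprimely on a twisted group algebra $R$ of $G$, and put $C=\C_G(A)$. Then $|\IBr_A(R)|=|\IBr(R_C)|$.
\end{thm}

\begin{proof}
We argue by induction on $|G|$. By Lemma~\ref{trivial} we may assume $G\neq C$. Let $N$ be minimal among the non-trivial $A$-stable normal subgroups of $G$, and put $H=CN$.

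\smallskip
\emph{Step 1: reduction to $G=CN$.}
Let $\theta\in\IBr_A(R_N)$, and take $T$ and $R'$ from Lemma~\ref{clifford}. We have $\C_{T/N}(A)=(H\cap T)/N$ by Lemma~\ref{coprime}(ii). The induction hypothesis for $R'$ and Lemma~\ref{trivial} give
$$|\IBr_A(R')|=|\IBr(R'_{(H\cap T)/N})|=|\IBr_A(R'_{(H\cap T)/N})|.$$
By Lemma~\ref{clifford} this says that $|\IBr_A(R\mid\theta)|=|\IBr_A(R_H\mid\theta)|$. Since $\C_H(A)=C$, we can sum over $\theta$, using Lemma~\ref{over}(i) for $R$ and for $R_H$. We obtain $|\IBr_A(R)|=|\IBr_A(R_H)|$. If $H<G$, induction completes the proof. So from now on $G=CN$.

\smallskip
\emph{Step 2: $N$ is non-abelian.}
Take $\sigma$ from Proposition~\ref{shift}. Proposition~\ref{brauer}(ii) for the group $\langle\sigma\rangle$ yields
$$|\IBr_A(R)|=|\IBr_{\langle\sigma\rangle}(R)|=|\IBr(R_C)|.$$

\smallskip
\emph{Step 3: $N$ is abelian.}
The subgroups $C\cap N$ and
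$$N_0=\{n\in N\mid R_n\text{ is central in }R_N\}$$
are $A$-stable and normal in $G=CN$, so each of them is $1$ or $N$. As $G\ne C$, we have $C\cap N=1$, and hence $N=[N,A]$.

Suppose that $N_0=1$. Then the identity is the only element of $N$ that is good for $R_N$, so $|\IBr(R_N)|=1$ by Proposition~\ref{brauer}(i). By Lemma~\ref{over}(ii), the group $A$ acts trivially on $\IBr(R)$, and Proposition~\ref{brauer}(ii) applies.

Suppose finally that $N_0=N$, so that $R_N$ is commutative. Its simple modules correspond to the algebra homomorphisms $R_N\to k$, and $\Hom(N,k^\times)$ permutes these transitively by multiplication. Since $N=[N,A]$, only the trivial element of $\Hom(N,k^\times)$ is fixed by $A$. By Lemma~\ref{coprime}(i), the set $\IBr_A(R_N)$ consists of a single character $\theta$. This character is then fixed by $C$, and so by $G$. Let $I$ be the kernel of the corresponding homomorphism $R_N\to k$. Then $IR$ is an ideal of $R$. From $R_N=k\oplus I$ and $G=N\rtimes C$ we get $R=R_C\oplus IR$. Hence the simple $R$-modules over $\theta$ are the simple modules of $R/IR\cong R_C$. By Lemma~\ref{over}(ii),
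$$|\IBr_A(R)|=|\IBr(R\mid\theta)|=|\IBr(R_C)|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
By Theorem~\ref{main} and Lemma~\ref{coprime}(iii), every subgroup $B\le A$ has exactly $|\IBr(\C_G(B))|$ fixed points on each of the two sets. Two finite $A$-sets with the same number of fixed points for every subgroup are isomorphic \cite[Lemma~13.23]{Is76}.
\end{proof}

\section{Unitriangular basic sets and normal subgroups}\label{unitri}

Write $\chi^0$ for the restriction of an ordinary character $\chi$ to the $\ell$-regular elements, and $d_{\chi,\phi}$ for the decomposition numbers. For sets $\cB$ and $\cC$ of ordinary and Brauer irreducible characters of a group, let $\Dec_{\cB,\cC}=(d_{\chi,\phi})_{\chi\in\cB,\phi\in\cC}$. This matrix is called \emph{unitriangular} if it is square, and lower unitriangular for suitable orderings of its rows and columns.

The going-up theorem \cite[Thm.~3.1]{FS23} is the case of the next result in which $G/N$ is abelian and every $\chi\in\cB$ extends to its stabilizer in $G$. In that case our hypothesis on restrictions holds by Gallagher's theorem \cite[Cor.~6.17]{Is76} and the Clifford correspondence. We keep two ideas from the proof in \cite{FS23}: the equivariance of the diagonal matching (see also \cite[2.3]{De17}), and the use of the least element of an orbit. No reordering of $\cB$ and no induction through subgroups of prime index are needed.

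\begin{thm}\label{goingup}
Let $N\unlhd G$, and let $\cB\subseteq\Irr(N)$ and $\cC\subseteq\IBr(N)$ be $G$-stable sets with $\Dec_{\cB,\cC}$ unitriangular. Assume that every member of $\Irr(G\mid\cB)$ has multiplicity-free restriction to $N$. Put $\widetilde\cC=\IBr(G\mid\cC)$. Then $\Dec_{\widetilde\cB,\widetilde\cC}$ is unitriangular for some $\widetilde\cB\subseteq\Irr(G\mid\cB)$.
\end{thm}

\begin{proof}
Write $\cB=\{\chi_1,\dots,\chi_n\}$ and $\cC=\{\phi_1,\dots,\phi_n\}$, with $d_{\chi_i,\phi_i}=1$ and $d_{\chi_i,\phi_j}=0$ for $j>i$. For $g\in G$ write $\chi_i^g=\chi_{u(i)}$ and $\phi_i^g=\phi_{v(i)}$. Then $d_{\chi_{u(i)},\phi_{v(i)}}=1$, so $v(i)\le u(i)$ for all $i$. As $u$ and $v$ are permutations, $u=v$. Thus $G$ acts on $\cB$ and on $\cC$ through one action on $\{1,\dots,n\}$.

For $\psi\in\widetilde\cC$, let $m(\psi)$ be the least $i$ such that $\psi$ lies over $\phi_i$. Fix $\psi$ and put $i=m(\psi)$, so that $i$ is the least element of its $G$-orbit $\cO$. Since $\psi$ occurs in $\Ind_N^G\phi_i$, it occurs in $(\Ind_N^G\chi_i)^0$. Choose $\Theta(\psi)\in\Irr(G\mid\chi_i)$ with $d_{\Theta(\psi),\psi}\ge1$. By hypothesis
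$$\Res^G_N\Theta(\psi)=\sum_{j\in\cO}\chi_j.$$

Suppose that $\psi'\in\widetilde\cC$ occurs in $\Theta(\psi)^0$. Each constituent of $\Res_N^G\psi'$ occurs in a conjugate of $\chi_i^0$, so some constituent $\phi_j$ occurs in $\chi_i^0$ itself. Hence $m(\psi')\le j\le i$.

By the minimality of $i$ in $\cO$, the only conjugate of $\phi_i$ occurring in $\chi_i^0$ is $\phi_i$. Conjugating, we see that $\chi_i$ is the only conjugate of $\chi_i$ whose reduction contains $\phi_i$. So $\phi_i$ has multiplicity $1$ in $\Res^G_N\Theta(\psi)^0$. Each $\psi'$ with $m(\psi')=i$ contributes at least $d_{\Theta(\psi),\psi'}$ to this multiplicity. It follows that $d_{\Theta(\psi),\psi}=1$, and that $d_{\Theta(\psi),\psi'}=0$ for all $\psi'\ne\psi$ with $m(\psi')\ge m(\psi)$.

Order $\widetilde\cC$ so that $m$ is non-decreasing. Then the matrix $(d_{\Theta(\psi),\psi'})_{\psi,\psi'\in\widetilde\cC}$ is lower unitriangular. In particular $\Theta$ is injective, and $\widetilde\cB=\Theta(\widetilde\cC)$ is as required.
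\end{proof}

\end{document}
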